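\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\eps}{\epsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\CC}{\widehat{\mathbb{C}}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\FF}{\mathcal{F}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Var}{Var}

\begin{document}
\title{Conformal invariance of the minimal spanning tree\\ of the Gaussian free field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
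Give each edge of a lattice domain a height, equal to the maximum of the metric graph Gaussian free field along it. We prove that the resulting minimal spanning tree has a scaling limit, that the limit is determined by the continuum field, and that it is conformally invariant. Its branches are the routes by which water drains from the landscape whose contours are the level lines of the field. One ingredient is an exact identity, valid on every finite network: a branch leaves the network according to harmonic measure.
\end{abstract}

\section{Introduction}

The planar Gaussian free field (GFF) is not a function, but it has level lines. Schramm and Sheffield \cite{SS09,SS13} identified them as $\mathrm{SLE}_4$ curves. The theory was developed for piecewise constant boundary data in \cite{WW17}, for regulated data by Powell and Wu \cite{PW17}, and for measure-valued data in \cite{LWu21}. The monotonicity theorem of \cite{PW17} shows that level lines of different heights are ordered like the contours of a landscape. A landscape also carries a second family of curves, transverse to the contours: the routes by which water leaves it. In this paper we construct these curves for the GFF.

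On a graph whose edges have heights, water poured at a vertex fills a lake, spills over the lowest pass, fills the next lake, and so on. The routes it takes form the minimal spanning tree. For independent heights in the plane, subsequential scaling limits were obtained in \cite{ABNW99} and a construction of the limit was proposed in \cite{CFN06}. Garban, Pete and Schramm \cite{GPS18} proved convergence on the triangular lattice. Their limit is invariant under similarities, but simulations \cite{Wil04} indicate that it is not conformally invariant, in contrast with the uniform spanning tree \cite{LSW04}. When the heights come from the GFF, we prove both convergence and conformal invariance. To our knowledge, this is the first minimal spanning tree for which conformal invariance is established.

\begin{definition}
A \emph{network} is a finite connected graph with conductances $c_e>0$ and a root $\partial$. Its \emph{metric graph GFF} $\phi$ vanishes at $\partial$, has density proportional to $\exp(-\frac12\sum_e c_e(\nabla_e\phi)^2)$ on the other vertices, and is extended to each edge $e$ by an independent Brownian bridge of duration $1/c_e$. The \emph{height} of $e$ is $M_e=\max_e\phi$. The \emph{minimal spanning tree} $T$ is the almost surely unique spanning tree minimizing $\sum_{e\in T}M_e$. The \emph{branch} of a vertex is its path to $\partial$ in $T$.
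\end{definition}

Let $D$ be a bounded planar domain whose boundary is a smooth Jordan curve. The network $G_n$ consists of the edges of $n^{-1}\Z^2$ with an end in $D$, with unit conductances and with all ends outside $D$ identified to form $\partial$. Write $\phi_n$ and $T_n$ for its field and tree, and $\gamma_n^z$ for the branch of the vertex nearest to $z\in D$.

We regard branches as planar curves modulo reparameterization, with the uniform distance. Let $\TT_n$ be the set of all branches, including the constant curves at the ends outside $D$. Sets of curves are compared in the associated Hausdorff distance, as in \cite{AB99}. Finally, $h$ denotes the zero boundary GFF in $D$.

\begin{theorem}\label{thm:conv}[Convergence]
As $n\to\infty$, the pair $(\phi_n,\TT_n)$ converges in law to a pair $(h,\TT)$, where $\TT$ is a compact set of continuous curves ending on $\partial D$. Jointly with this, $\gamma^z_n$ converges to a curve $\gamma^z$ for every $z$ in any fixed countable subset of $D$.
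\end{theorem}

\begin{theorem}\label{thm:det}[Determination]
The set $\TT$ and the curves $\gamma^z$ are almost surely measurable functions of $h$. In particular, the convergence holds in probability in any coupling in which $\phi_n\to h$ in probability.
\end{theorem}

\begin{theorem}\label{thm:conf}[Conformal invariance]
Let $f:D\to D'$ be a conformal map between two such domains. Almost surely,
\[ f(\TT(h))=\TT(h\circ f^{-1}),\qquad f(\gamma^z(h))=\gamma^{f(z)}(h\circ f^{-1}).\]
\end{theorem}

The next identity is used to prove these theorems, but needs no planarity.

\begin{theorem}\label{thm:harm}[Harmonic measure]
In any network, the last edge of the branch of a vertex $z$ has the same law as the last edge of the random walk from $z$ stopped at $\partial$. Consequently:
\begin{enumerate}
\item[(1)] Kirchhoff's formula $\PP(e\in T)=c_eR_{\mathrm{eff}}(x,y)$ holds for every edge $e=xy$.
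\item[(2)] The end point of $\gamma^z$ has the law of harmonic measure on $\partial D$ seen from $z$.
\end{enumerate}
\end{theorem}

We now describe the proof. Aru, Lupu and Sep\'ulveda \cite{ALS20b,ALS23} showed that the clusters of $\{\phi_n\le m\}$ converge to sets that are determined by $h$ and bounded by its level lines. This does not identify the tree, because a branch depends on comparisons between passes of arbitrarily small size and nearly equal height.

To control these comparisons we flood the landscape from one cluster, raising the level in steps of size $\eps$. We ask whether a given point drains into a given arc of the initial shore. At each step, the answer can be passed from one shore to the next using the continuum clusters alone, except on an event of probability $O(\eps^2\log(1/\eps))$. There are $O(1/\eps)$ steps, so the total error vanishes with $\eps$. This determines where the tree enters each cluster. A separate argument shows that such entrance points are dense along every branch.

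Several ideas are borrowed. The error bound combines an exact formula of Lupu and Werner \cite{LW18} with the second moment method used for random coverings of the circle \cite{She72}. Following boundary points through a growth process by their harmonic measure goes back to Norris and Turner \cite{NT12}. The variables in Section~\ref{sec:harm} are those of Pitman's $2M-X$ theorem \cite{Pit75}. Drainage basins of the metric graph GFF appear in \cite{LW18}, where flooding from the boundary is related to a random pseudo-metric. Its conjectured limit, the conformally invariant metric on $\mathrm{CLE}_4$, was recently constructed together with its geodesics in \cite{KKMT26}. We do not use that work.

\medbreak
\noindent\textbf{Outline.} Section~\ref{sec:prelim} collects what we need about clusters. Theorem~\ref{thm:harm} is proved in Section~\ref{sec:harm}, and the error bound for one step in Section~\ref{sec:cross}. Section~\ref{sec:tight} gives tightness, and Section~\ref{sec:entr} identifies the entrance points. Theorems~\ref{thm:conv} to~\ref{thm:conf} follow in Section~\ref{sec:end}.

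\section{Preliminaries}\label{sec:prelim}

\subsection{Clusters of the metric graph GFF}

An edge is \emph{$m$-open} if $M_e\le m$. An \emph{$m$-path} is a path of $m$-open edges, and an \emph{$m$-cluster} is a connected component of the graph they form. If $K$ is an $m$-cluster and $m'\ge m$, then $K(m')$ is the $m'$-cluster containing $K$. We count $\{\partial\}$ as a $0$-cluster, and call the clusters containing it \emph{boundary clusters}. By Kruskal's algorithm, the vertices of a cluster span a subtree of $T$. Hence
\begin{equation}\label{eq:convex}
\text{the path in $T$ between two vertices of an $m$-cluster is an $m$-path.}
\end{equation}

Let $K$ be an $m$-cluster. A \emph{front vertex} is a vertex outside $K$ adjacent to $K$. An \emph{$\eps$-piece} of $K$ is a component of the graph obtained from $K(m+\eps)$ by deleting the vertices of $K$. The \emph{feet} of a piece are those of its vertices that are joined to $K$ by an $(m+\eps)$-open edge.

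To explore $K$ means to reveal the corresponding component of $\{\phi\le m\}$ in the metric graph, and the field on it. The unexplored part has one boundary point on each edge from $K$ to a front vertex. Unexplored intervals of edges with both ends in $K$ play no role. We call $K$ \emph{Markovian} if, given the exploration, $\phi-m$ is a zero boundary GFF on the unexplored part, with no further vertex pinned.

The least Dirichlet energy of a function with values $F$ at the boundary points is
\[\sum_{\{b,b'\}}\Lambda(b,b')(F(b)-F(b'))^2\]
for some $\Lambda\ge0$. For disjoint sets $A,A'$ of front vertices, let $\Lambda(A,A')$ be the sum of $\Lambda(b,b')$ over the boundary points $b$ attached to $A$ and $b'$ attached to $A'$.

\begin{proposition}[{\cite[Proposition 2]{LW18}}]\label{prop:LW}
If $K$ is Markovian and $A$ is a set of front vertices, then conditionally on the exploration
\[\PP(\text{no $\eps$-piece has feet in both $A$ and $A^c$})=\exp(-2\eps^2\Lambda(A,A^c)).\]
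\end{proposition}

\begin{proposition}[\cite{Lup16,ALS20b}]\label{prop:iso}
Let $a\ge0$. The field $\phi_n+a$ can be coupled with a critical loop soup on the metric graph and an independent Poisson process of excursions from $\partial$, of intensity proportional to $a^2$, so that its sign clusters are the clusters of loops and excursions. Given $|\phi_n+a|$, the sign clusters not attached to $\partial$ have independent fair signs. As $n\to\infty$, the excursions of diameter greater than any given $\eta>0$ converge to those of a Poisson process of Brownian excursions in $D$.
\end{proposition}

By symmetry, the same holds for $a-\phi_n$.

\subsection{Scaling limits of clusters}

We draw a cluster as the union of its edges. To a boundary cluster we add the lattice edges with both ends outside $D$. The \emph{mass} $\nu(K)$ of an $m$-cluster is the integral of $|\phi_n-m|1_K$, interpolated to the plane as in \cite{ALS23}. The following is our input from the theory of level lines.

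\begin{proposition}[\cite{ALS20a,ALS20b,ALS23,AS18}]\label{prop:ALS}
The following hold jointly with the convergence $\phi_n\to h$.
\begin{enumerate}
\item[(1)] The sign clusters of $\phi_n$, listed by decreasing diameter, converge in the Hausdorff distance, together with their signs and masses. The limits are disjoint continua in $D$, with positive masses and with diameters tending to zero.
\item[(2)] For $m>0$, the boundary $m$-cluster converges to the union of $\CC\setminus D$ and the first passage set of $h$ of level $m$.
\end{enumerate}
All these sets are measurable, conformally covariant functions of $h$, and their complementary components are Jordan domains.
\end{proposition}

For $g\in C_c^\infty(D)$, the Cameron--Martin density of $\phi_n+g$ with respect to $\phi_n$ is bounded in $L^2$ and converges to the continuum density. So (1) also holds for $\phi_n+g$ and $h+g$.

Statements about $G_n$ of the form ``for each $\eta>0$ there is $\delta>0$'' are meant in probability: the chance of failure tends to zero as $n\to\infty$ and then $\delta\to0$. By Skorokhod's theorem, along a subsequence we can make countably many such statements hold almost surely for large $n$, with random $\delta$, and make countably many tight quantities converge almost surely. We do this when convenient, writing $K_n\to K$ for a cluster and its limit.

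\begin{lemma}\label{lem:clusters}
Fix $m\in\R$ and $\eta>0$.
\begin{enumerate}
\item[(1)] The $m$-clusters converge to disjoint continua, of which only finitely many have diameter at least $\eta$. These are measurable, conformally covariant functions of $h$, with Jordan complementary components. Except for the boundary cluster, they lie in $D$ and have positive limiting mass.
\item[(2)] There is $\delta>0$ such that any two vertices at distance at most $\delta$, which lie in $m$-clusters of diameter at least $\eta$, are joined within one cluster by a path of diameter at most $\eta$.
\item[(3)] Each of the following has probability tending to one as $n\to\infty$ and then $H\to\infty$: all $(-H)$-clusters have diameter at most $\eta$; every path of diameter at least $\eta$ meets the boundary $H$-cluster; the boundary $(1/H)$-cluster stays within $\eta$ of $\CC\setminus D$.
\item[(4)] For $z\in D$ there is $\delta>0$ such that $B(z,\eta)\setminus B(z,\delta)$ contains an $m$-open circuit around $z$, and also a circuit around $z$ on which $\phi_n>m$. In particular, $z$ lies in no limit cluster.
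\end{enumerate}
\end{lemma}

\begin{proof}
The loop soup clusters have the law of the sign clusters of $\phi_n$. By Proposition~\ref{prop:ALS}, those of diameter at least $\eta$ are therefore tight in number and stay away from $\partial D$.

(1) By Proposition~\ref{prop:iso}, the non-boundary $m$-clusters are among the loop soup clusters. So the large ones lie, with high probability, in a compact subset of $D$. If $g=-m$ near this subset, they are negative clusters of $\phi_n+g$, and Proposition~\ref{prop:ALS} applies. Disjointness from the limit of the boundary cluster will follow from (2).

(3) Excursions of large intensity cut $D$ into parts of small diameter, which gives the first two claims. At small intensity all excursions are small with high probability, and then so are the loop soup clusters they meet. This gives the third.

(2) Suppose that two sequences of vertices in large $m$-clusters converge to the same point of $D$. Take a small rational disc $B$ containing that point. Choose $g$ with $g=-m$ on $B$, $g\ge-m$ on $3B$, and $g\ge H$ on $3B\setminus 2B$. By (3), for large $H$ no negative cluster of $\phi_n+g$ crosses this annulus. Both vertices lie in negative clusters of $\phi_n+g$ with diameter bounded below. Distinct clusters have disjoint limits, so the two clusters coincide for large $n$. This provides an $m$-path in $3B$.

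Near $\partial D$ only the boundary cluster matters. A vertex of it that is close to $\partial D$ lies on an excursion, or in a loop soup cluster meeting an excursion, and that loop soup cluster is small. A Brownian excursion meets $\partial D$ only at its ends. So the vertex is joined to $\partial$ by a path of small diameter.

(4) Let $\mathfrak h_j$ be the harmonic extension of $\phi_n$ into $B(z,2^{-j})$. The circle averages of $h$ about $z$ form a Brownian motion, and the oscillations of $\mathfrak h_j$ on $B(z,2^{-j-1})$ are tight. Hence the first $j$ with $2^{-j}<\eta$ and $\mathfrak h_j\le m-H$ on $B(z,2^{-j-1})$ is tight in $n$. For this $j$, the field $\phi_n-\mathfrak h_j$ is a zero boundary GFF in $B(z,2^{-j})$. By Proposition~\ref{prop:iso}, when $H$ is large it is at most $H$ on a circuit in $B(z,2^{-j-1})\setminus B(z,2^{-j-2})$ with high probability. The second circuit follows by symmetry.
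\end{proof}

Item (2) says that the $K_n$ are uniformly locally connected. We use two standard consequences.
\begin{itemize}
\item[(a)] A limit cluster $K$ is path connected, and every path in $K$ is a uniform limit of paths in $K_n$.
\item[(b)] Let $O$ and $O_n$ be the components of $\CC\setminus K$ and $\CC\setminus K_n$ containing a point $y$. Let $\Phi,\Phi_n$ be their conformal maps to the unit disc, normalized at $y$. Then $\Phi_n^{-1}\to\Phi^{-1}$ uniformly on the closed disc. As $O$ is Jordan, $v_n\to v$ with $v_n\in O_n$ implies $\Phi_n(v_n)\to\Phi(v)$. Finitely many points $y$ account for all components of $\CC\setminus K_n$ of diameter at least $\eta$.
\end{itemize}
The first follows by chaining the short paths in (2). The second follows from the length--area argument of \cite[Section 2.2]{Pom92}; see in particular Corollary 2.4 there.

\subsection{Flooding from a large cluster}

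A non-boundary cluster selected by its size is not Markovian, both because of the selection and because $\phi_n(\partial)$ is pinned. Averaging over the level removes both obstacles. Let $U$ be uniform on $[0,1]$ and independent of the fields, and let $\LL=U+\mathbb Q$.

Fix a rational $q\le-1$ and an index $i$. Let $m_0=U+q$, and let $K_n$ be the $i$-th largest $m_0$-cluster. For $\eps>0$ put $m_k=m_0+k\eps$. Let $\psi=\phi_n-m_0$, and let $\FF_k$ record the explorations of $K_n(m_0),\dots,K_n(m_k)$ for the field $\psi$. Note that $\FF_k$ does not record $m_0=-\psi(\partial)$ until $\partial$ has been reached.

\begin{lemma}\label{lem:palm}
Let $\beta>0$. There are $C<\infty$ and $d>0$, independent of $\eps$, such that the following hold for large $n$.
\begin{enumerate}
\item[(1)] Outside an event of probability $\beta$, the law of $(\psi,K_n)$ is dominated by a measure $\widehat\PP_n$ of total mass at most $C$, under which every $K_n(m_k)$ is Markovian given $\FF_k$.
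\item[(2)] With probability at least $1-\beta$, every $K_n(m_k)$ either contains $\partial$ or is at distance at least $d$ from $\partial D$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $Q$ be the infinite measure governing $\phi_n-m_0$ when $m_0$ has Lebesgue measure on $\R$. It has density proportional to $\exp(-\frac12\sum(\nabla_e\psi)^2)$ with no vertex pinned. So for any vertex $x$ it is also a Lebesgue mixture of fields pinned at $x$. Let $K_x$ be the $0$-cluster of $x$ for $\psi$. By the strong Markov property \cite{Lup16}, each $K_x(k\eps)$ is Markovian under $Q$. Define $\widehat\PP_n$ as the sum over $x$ of the laws of $(\psi,K_x)$ under
\[\frac{\nu(K_x)^2}{\eta^2\,\#K_x}\,1\{\partial\notin K_x,\ \diam K_x\ge\eta\}\,dQ,\]
where $\#K_x$ is the number of vertices. The weight is $\FF_0$-measurable, so the Markov property persists. Domination holds on the event that $K_n$ has mass and diameter at least $\eta$, which has probability at least $1-\beta$ for small $\eta$.

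Since signs are independent, $\E\sum_K\nu(K)^2\le\Var(\int\phi_n)\le C$ at each fixed level, the sum being over non-boundary clusters. Thus $\widehat\PP_n(|m_0|\le H)\le CH/\eta^2$. Given $\FF_0$, the variable $m_0=-\psi(\partial)$ is a centered Gaussian. Its variance is the effective resistance from $\partial$ to the explored set, which is at most $C(\eta)$. For large $H$, the event $|m_0|\le H$ therefore carries half of the total mass.

(2) Let $\tau$ be the first $k$ at which the claim fails. Under $\widehat\PP_n$ and given $\FF_\tau$, the level $m_\tau$ is a centered Gaussian with variance at most $C/\log(\eta/d)$. Indeed, the cluster and $\partial D$ both cross an annulus with radii of order $d$ and $\eta$. So for fixed $\delta>0$, the event $\{\tau<\infty,\ m_\tau>\delta\}$ is unlikely for small $d$. If instead $m_\tau\le\delta$, then $K_n(\delta)$ comes within $d$ of $\partial D$. This is unlikely if we first take $\delta$ small and then $d$, by Lemma~\ref{lem:clusters}(3) and (1).
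\end{proof}

\section{Harmonic measure---proof of Theorem \ref{thm:harm}}\label{sec:harm}

For $e=vw$ set $W_e=2M_e-\phi(v)-\phi(w)$, and let $p_e$ be the centered Gaussian density of variance $1/c_e$. By the reflection principle, the joint density of the vertex values and the $W_e$ is proportional to
\begin{equation}\label{eq:density}
\prod_{e}\bigl(-p_e'(W_e)\bigr)\,1\{|\nabla_e\phi|\le W_e\}.
\end{equation}
Fix a generic $W$. Then $\phi$ ranges over the bounded polytope $\Pi=\{\phi:|\nabla_e\phi|\le W_e\text{ for all }e\}$, on which the heights $M_e=\frac12(W_e+\phi(v)+\phi(w))$ are affine functions.

Fix an edge $b$ joining a vertex $x$ to $\partial$. Define a piecewise constant vector field $X$ on $\Pi$ by
\[X_v(\phi)=1\{\text{the branch of $v$ ends with $b$}\},\qquad v\ne\partial.\]
We compute its flux across the interior walls and the facets of $\Pi$.
\begin{itemize}
\item The tree changes only across walls $\{M_e=M_{e'}\}$, and at a generic point of such a wall it can only exchange $e$ for $e'$. Let $S$ be the set of vertices that $e$ separates from $\partial$ in the tree. The jump of $X$ is $0$ or $\pm1_S$. Each of $e,e'$ has exactly one end in $S$, so adding a multiple of $1_S$ to $\phi$ leaves $M_e-M_{e'}$ unchanged. The jump is thus tangent to the wall, and $X$ has zero divergence as a distribution.
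\item At a generic point of the facet $\{\phi(v)-\phi(w)=W_e\}$ we have $M_e=\phi(v)$, while all other edges at $v$ are higher. Hence $e\in T$. If $e\neq b$, this gives $X_v=X_w$, with the convention $X_\partial=0$, so $X$ is tangent to the facet. If $e=b$, then $X_x=1$.
\end{itemize}
The divergence theorem for $\phi(z)X$ now gives
\[\int_\Pi X_z\,d\phi=\int_{\Pi\cap\{\phi(x)=W_b\}}\phi(z)-\int_{\Pi\cap\{\phi(x)=-W_b\}}\phi(z).\]
Integrate over $W$ against the weight in \eqref{eq:density}. On the right, each $e\ne b$ contributes $p_e(\nabla_e\phi)$, and $b$ contributes $-p_b'(\phi(x))=c_b\phi(x)p_b(\phi(x))$. Therefore
\[\PP(\text{the branch of $z$ ends with $b$})=c_b\,\E[\phi(z)\phi(x)].\]
The covariance is the Green's function, so the right side is the probability that the random walk from $z$ ends with $b$.

Changing the root only adds a constant to $\phi$, and so does not affect $T$. Taking $\partial=y$ and $z=x$ gives (1). Item (2) will follow from Theorem~\ref{thm:conv} and the convergence of random walk to Brownian motion. \qed

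\section{Estimates on crossing probabilities}\label{sec:cross}

We show that the feet of a piece are close together, except with probability of order $\eps^2$.

\begin{lemma}\label{lem:cut}
Let $K$ be a Markovian cluster in $G_n$ that contains $\partial$ or is at distance at least $d$ from $\partial D$. Let $\Phi$ map a component $O$ of $\CC\setminus K$ conformally onto the unit disc, and call $\arg\Phi(v)$ the \emph{angle} of $v\in O$. Let $I=[\theta_0-w,\theta_0+w]$ with $w\le1/10$, and suppose that $1-|\Phi(v)|\le w$ for all front vertices $v\in O$. Then, for $n$ large depending on $d$,
\[\PP(\text{an $\eps$-piece in $O$ has feet with angles in $I$ and outside $2I$})\le C(d)\,\eps^2,\]
conditionally on the exploration. Here $2I$ is the concentric arc of twice the length.
\end{lemma}

\begin{proof}
On the disc we use the coordinates $\xi=2-|\theta-\theta_0|/w$ and $\zeta=(1-r)/w$. For $t\in(0,1)$, let $A_t$ be the set of front vertices in $O$ with $\xi>t$. Let $E_t$ be the event that no piece has feet in both $A_t$ and $A_t^c$. The event in the lemma excludes every $E_t$.

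Let $s<t$. On $E_s\cap E_t$, no piece has feet in both $A_s\setminus A_t$ and its complement. Three applications of Proposition~\ref{prop:LW} give
\begin{equation}\label{eq:second}
\frac{\PP(E_s\cap E_t)}{\PP(E_s)\PP(E_t)}\le\exp\bigl(4\eps^2\Lambda(A_t,A_s^c)\bigr).
\end{equation}
Put $g=t-s$. We claim that
\begin{equation}\label{eq:log}
\Lambda(A_t,A_s^c)\le C(d)\log(e/g).
\end{equation}
It suffices to find a function on the vertices outside $K$ that is $1$ on $A_t$, is $0$ on $A_s^c$, and has energy at most this bound. Indeed, we may give each boundary point the value of its front vertex.

Let $\chi$ be a smooth cutoff, equal to $1$ on $[0,1]$ and to $0$ beyond $2$, and set
\[F=\chi(\zeta)\min\Bigl\{1,\frac{(\xi-s)_+}{g+\zeta}\Bigr\}.\]
Its gradient is at most $C/(w(g+\zeta))$, and vanishes unless $|\xi-s|\le C(g+\zeta)$ and $\zeta\le C$. The supremum $\rho$ of $|\nabla F|$ over a hyperbolic ball of fixed radius obeys the same bounds with a larger $C$. Hence $\int\rho^2\le C\log(e/g)$.

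An edge between two lattice points of $O$ is at lattice distance at least $1$ from $K$. By Koebe's distortion theorem, the squared increment of $F\circ\Phi$ along it is at most $C$ times the integral of $\rho^2$ over the image of the disc having that edge as a diameter. These discs have bounded overlap. So $F\circ\Phi$, extended by zero to the other components, has discrete energy at most $C\log(e/g)$. It vanishes on $A_s^c$.

Two corrections remain. First, a vertex of $A_t$ at which $F<1$ satisfies $0<\xi-t<\zeta$ and $1-F\le\zeta/(g+\zeta)$. Front vertices are at lattice distance exactly $1$ from $K$, and at hyperbolic distance bounded below from $\infty$ if $\infty\in O$. By Koebe's theorem, a hyperbolic unit ball contains boundedly many of them. There are thus $O(1)$ of these exceptional vertices for each dyadic range of $\zeta$, and raising their values to $1$ costs at most $C\log(e/g)$.

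Second, if $\partial\notin K$, the function must take a single value at $\partial$. We multiply it by a Lipschitz cutoff that vanishes within $d/3$ of $\CC\setminus D$ and equals $1$ beyond distance $2d/3$. This at most doubles the energy and adds $C(d)$. So \eqref{eq:log} holds.

The variable $Z=\int_0^1 1_{E_t}\PP(E_t)^{-1}dt$ has mean $1$. For small $\eps$, Chebyshev's inequality with \eqref{eq:second} and \eqref{eq:log} gives
\[\PP(Z=0)\le\Var Z\le\int_0^1\!\!\int_0^1\Bigl[\Bigl(\frac{e}{|t-s|}\Bigr)^{C\eps^2}-1\Bigr]ds\,dt\le C'\eps^2.\qedhere\]
\end{proof}

\begin{corollary}\label{cor:feet}
Let $K_n$ be either $\{\partial\}$ or a cluster as in Lemma~\ref{lem:palm}. For every $\eta>0$,
\[\lim_{\eps\to0}\limsup_{n\to\infty}\PP(\text{an $\eps$-piece of $K_n$ has two feet at distance at least $\eta$})=0.\]
\end{corollary}

\begin{proof}
By (b), such a piece lies in one of a tight number of components, and the angles of the two feet differ by an amount bounded below. Apply Lemma~\ref{lem:cut} to a finite cover of the circle by short arcs. In the second case, do this under $\widehat\PP_n$.
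\end{proof}

\section{Tightness}\label{sec:tight}

We show that every long path in the tree passes through clusters of arbitrarily low level. Call a disc $B$ of radius $r$ \emph{$(m,\eps,\delta)$-good} for a field if every $(m+\eps)$-path from $B$ to the complement of $2B$ contains two vertices that are at least $\delta r$ apart and are joined by an $m$-path in $3B$.

\begin{lemma}\label{lem:good}
For all $E<\infty$ and $p>0$ there are $\eps,\delta>0$ such that the following holds when $nr$ is large. Let $\phi$ be the zero boundary field in $4B$. Let $\mathfrak h$ be discrete harmonic in $4B$, with energy at most $E$ in $\frac72B$. Then for every $m\in\R$, the disc $B$ is $(m,\eps,\delta)$-good for $\phi+\mathfrak h$ with probability at least $1-p$.
\end{lemma}

\begin{proof}
Rescale so that $r=1$. By shifting $m$ we may assume that $\mathfrak h$ vanishes at the center, so that $|\mathfrak h|\le C(E)$ near $3B$. If $m$ is very negative, there is no crossing at all, by Lemma~\ref{lem:clusters}(3). If $m$ is very positive, the excursions of Proposition~\ref{prop:iso} supply an $m$-path in $3B$ containing two circuits around $B$ in $2B\setminus B$, at distance at least $1/4$ from each other. Both statements hold with high probability.

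For $m$ in the remaining bounded range, a Cameron--Martin shift of bounded norm removes $\mathfrak h$ on $3B$ and moves the level to any point of $[-2,-1]$. It is therefore enough to treat $\mathfrak h=0$ and $m=U-2$, with a smaller $p$.

Let $S(m')$ be a subsequential limit of the union of the $m'$-paths that start in $B$ and are stopped on leaving $2B$. The sets $S(m+\eps)$ decrease as $\eps\downarrow0$, and they contain $S(m)$. By the Cameron--Martin theorem, their laws converge to that of $S(m)$ in total variation. Hence they decrease to $S(m)$ almost surely. Moreover, $S(m)$ lies in the finitely many disjoint $m$-clusters of diameter at least $1$.

We choose parameters in the following order, each statement holding with probability close to one.
\begin{itemize}
\item By Lemma~\ref{lem:clusters}(2), choose $\delta<1/10$ such that vertices of these clusters within $3\delta$ of each other are joined by an $m$-path of diameter at most $1/2$.
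\item By Corollary~\ref{cor:feet}, choose $\eps_1$ such that no $\eps_1$-piece of these clusters has two feet at least $\delta/2$ apart.
\item By Lemma~\ref{lem:clusters}(2) at level $m+\eps_1$, choose $\rho$ such that vertices of large $(m+\eps_1)$-clusters within $2\rho$ of each other are joined by an $(m+\eps_1)$-path of diameter at most $\delta/10$. Take $\rho$ also much smaller than the distances between the $m$-clusters above.
\item Choose $\eps<\eps_1$ such that $S(m+\eps)$ lies within $\rho$ of $S(m)$.
\end{itemize}
An $(m+\eps)$-path crossing $2B\setminus B$ then stays within $2\rho$ of a single $m$-cluster $K_n$. A subpath of diameter $\delta$ avoiding $K_n$ would belong to an $\eps_1$-piece with feet at least $\delta/2$ apart. So every subpath of diameter $\delta$ meets $K_n$. The path therefore contains two vertices of $K_n$ at distance between $\delta$ and $3\delta$, and these are joined in $3B$.
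\end{proof}

\begin{proposition}\label{prop:descent}
There is a rational constant $\eps_*>0$ with the following property. For every $m\in\R$ and $\eta>0$ there is $\delta>0$ such that every $(m+\eps_*)$-path of diameter at least $\eta$, at distance at least $\eta$ from $\partial D$, contains two vertices of one $m$-cluster that are at least $\delta$ apart.
\end{proposition}

\begin{proof}
Cover the plane by discs of radius $r\ll\eta$ centered on $r\Z^2$. Take $k$ of them, $B_1,\dots,B_k$, such that the $5B_i$ are disjoint and contained in $D$. Let $\mathfrak h_i$ be the harmonic extension of $\phi_n$ into $4B_i$, and let $Y$ be the sum of the energies of the $\mathfrak h_i$ in $\frac72B_i$.

The quadratic form $Y$ is at most the Dirichlet energy of $\phi_n$, and $\E Y\le Ck$. Diagonalizing it gives $\E e^{Y/4}\le e^{Ck}$. If $Y\le Ek/2$, then at least half of the $\mathfrak h_i$ have energy at most $E$. Given the $\mathfrak h_i$, the fields $\phi_n-\mathfrak h_i$ are independent. So Lemma~\ref{lem:good} gives
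\[\PP(\text{no $B_i$ is good})\le e^{Ck-Ek/8}+p^{k/2}.\]

The discs met by a path of diameter $\eta$ contain a connected family of size $j=\lfloor\eta/(4r)\rfloor$. There are at most $C(D)r^{-2}C^j$ such families. Each contains $k\ge cj$ discs as above, where $c$ and $C$ are absolute. Fix $E$ large and $p$ small enough for the union bound to be at most $C(D)r^{-2}e^{-j}$. This fixes $\eps_*$, independently of $m$, $\eta$ and $r$. Letting $r\to0$, every path in question meets a good disc with high probability.
\end{proof}

\begin{corollary}\label{cor:tight}
For every $\ell\in\R$ and $\eta>0$ there is $\delta>0$ such that every path in $T_n\setminus\{\partial\}$ of diameter at least $\eta$ contains an $\ell$-path of diameter at least $\delta$. Moreover, the sequence $\TT_n$ is tight.
\end{corollary}

\begin{proof}
We first show that such a path cannot stay within $\rho$ of $\partial D$, for small $\rho$. By Corollary~\ref{cor:feet}, choose $\eps$ such that the feet of each $\eps$-piece of $\{\partial\}$ are within $\eta/10$ of each other. By Proposition~\ref{prop:iso}, for small $\rho$ every boundary arc of length $\eta/20$ is the start of an $\eps$-path of diameter at most $\eta/20$ that reaches distance $2\rho$ from $\partial D$. A tree path of diameter $\eta$ within $\rho$ of $\partial D$ would meet two of these, with starting points at least $\eta/4$ apart. By \eqref{eq:convex} they would belong to one piece, a contradiction.

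So the path has a subpath whose diameter and distance from $\partial D$ are bounded below. By Lemma~\ref{lem:clusters}(3), for large $H$ this subpath meets the boundary $H$-cluster at two well separated vertices. By \eqref{eq:convex}, it contains an $H$-path of diameter bounded below. Each application of Proposition~\ref{prop:descent} and \eqref{eq:convex} lowers the level by $\eps_*$, and finitely many applications bring it below $\ell$.

Now take $\ell$ so low that all $\ell$-clusters have diameter at most $\eta$. The number $N$ of those with diameter at least $\delta$ is tight, and a branch meets each of them in a single subpath. So every branch is a concatenation of at most $2N+1$ subpaths of diameter at most $2\eta$. This is the compactness criterion of \cite{AB99}.
\end{proof}

\section{Determination of the entrance points}\label{sec:entr}

Let $y$ be a fixed point of $D$, or $y=\partial$. For a cluster $K_n$, consider the first vertex of $K_n$ on the path in $T_n$ from $y$ to $K_n$. We pass to a subsequence along which these vertices converge, for all large clusters with levels in $\LL$, jointly with everything above. Call the limit $\pi(K,y)$.

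\begin{proposition}\label{prop:entr}
Let $K$ be the limit of a cluster as in Lemma~\ref{lem:palm}. Then $\pi(K,y)$ is almost surely a function of $(h,U)$. This function does not depend on the subsequence and is conformally covariant.
\end{proposition}

\begin{proof}
Fix a small rational $\eps>0$, and write $K_k=K(m_k)$. When $y=\partial$, we identify $y$ with $\infty\in\CC$. As long as $y\notin K_k$, let $O_k$ be the component of $\CC\setminus K_k$ containing $y$, and let $e_k=\pi(K_k,y)\in\partial O_k$. Lengths on $\partial O_k$ are measured after mapping $O_k$ to the unit disc with $y\mapsto0$.

If $y\in D$, let $K'$ be the largest $m_0$-cluster, other than $K$, that separates $y$ from $K$. It exists by Lemma~\ref{lem:clusters}(4). If $y=\partial$, let $K'=\partial D$. Let $N$ be the first $k$ with $K'\subset K_{k+1}$. By Lemma~\ref{lem:clusters}(3), $\eps N$ is tight as $\eps\to0$.

\medbreak
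\noindent\emph{Step 1: a rule that uses only the continuum clusters.}
A \emph{link} at step $k$ is a path in $K_{k+1}$ that ends on $\partial O_k$ and lies in $O_k$ until then. A constant path on $\partial O_k$ counts as a link. For an arc $R$, let $R^j$ be what remains after removing length $j\eps^2$ at each end.

We split each $\partial O_k$ into two complementary arcs $R_k$ and $B_k$, one of which may be empty. The arc $R_0$ is any measurable function of $K_0$. Given $R_k$ and $B_k$, let $S_R$ and $S_B$ be the sets of points of $\partial O_{k+1}$ that have a link to $R_k^3$ and to $B_k^3$, respectively. Choose $R_{k+1}$ and $B_{k+1}$ measurably, in such a way that their closures contain $S_R$ and $S_B$ whenever this is possible. Thus $R_k$ is a function of $K_0,\dots,K_k$.

We will show that, with probability tending to one as $\eps\to0$,
\begin{equation}\label{eq:rule}
e_0\in R_0\quad\Longleftrightarrow\quad K'\text{ has a link to }R_N^3\text{ at step }N.
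\end{equation}
The right side is a function of $(h,U)$ that does not involve the subsequence. Countably many choices of $R_0$ separate the points of $\partial O_0$, so this will prove the first two assertions.

\medbreak
\noindent\emph{Step 2: bad steps are rare.}
Approximate the function defining $R_k$ by continuous functions of $K_0,\dots,K_k$. This gives $\FF_k$-measurable arcs of the unit circle that converge in probability, as $n\to\infty$, to the images of $R_k$ and $B_k$. We keep the same names for them. Call step $k$ \emph{bad} for $G_n$ if one of the following occurs.
\begin{enumerate}
\item[(i)] On the tree path from $y$ to $K_n(m_k)$, the last vertex before $K_n(m_k)$ has its angle outside $R_k^7\cup B_k^7$.
\item[(ii)] For some $1\le j\le4$, an $\eps$-piece of $K_n(m_k)$ has a foot with angle in $R_k^{j+1}$ and a foot with angle outside $R_k^j$; or the same happens for $B_k$.
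\end{enumerate}
We work under the measure $\widehat\PP_n$ of Lemma~\ref{lem:palm}. We consider only steps at which the cluster contains $\partial$ or is at distance at least $d$ from $\partial D$.

The arc $R_k^{j+1}$ is covered by $O(\log(1/\eps))$ arcs $I$ with $2I\subset R_k^j$, and likewise for $B_k$. By (b), the hypothesis of Lemma~\ref{lem:cut} on front vertices holds for large $n$. So (ii) has conditional probability at most $C\eps^2\log(1/\eps)$.

For (i), contract the explored set to a root. The image of $T_n$ is the minimal spanning tree of the contracted network. By Theorem~\ref{thm:harm}, the conditional probability of (i) is the probability of the corresponding event for random walk on $G_n$. If $O_k\subset D$, this is asymptotically at most $C\eps^2$, by (b) and the convergence of harmonic measure.

Otherwise $O_k$ contains $\CC\setminus D$. Let $\omega_x$ be the hitting distribution on $\partial O_k$ of Brownian motion from $x$ killed on $\partial D$, with $\omega_\infty=0$. Let $x_0\in D$ be at distance $d/2$ from $\partial D$. Decompose a trajectory at its successive returns from $\partial D$ to the curve at distance $d/2$, and apply Harnack's inequality along that curve. This shows that harmonic measure in $O_k$ from $y$, and any limit of the hitting distribution of the walk on $G_n$, are both comparable to
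\begin{equation}\label{eq:harnack}
\omega_y+(1-|\omega_y|)\,\omega_{x_0}.
\end{equation}
The constants depend only on $D$, $d$ and $\diam K$. So the bound $C\eps^2$ holds here too.

We now sum over $O(1/\eps)$ steps and use Lemma~\ref{lem:palm}. For every $\beta>0$,
\[\limsup_{n\to\infty}\PP(\text{some step $k\le N$ is bad})\le\beta+C(\beta)\,\eps\log(1/\eps).\]
By Fatou's lemma, it remains to prove \eqref{eq:rule} on the event that no step is bad for infinitely many $n$. We restrict to those $n$.

\medbreak
\noindent\emph{Step 3: the rule is correct if no step is bad.}
We use the following fact twice. If vertices of an $\eps$-piece of $K_n(m_k)$ approach $a\in\partial O_k$, then the piece has feet approaching $a$. Indeed, Lemma~\ref{lem:clusters}(2) at level $m_{k+1}$ joins these vertices to $K_n(m_k)$ by short paths. By (b), the angles of these feet approach the angle of $a$.

First, a link to $R_k^3$ and a link to $B_k^3$ are disjoint. Otherwise $K_{k+1}$ contains a path from $R_k^3$ to $B_k^3$ that lies in $O_k$ except at its ends. By (a), any compact part of its interior is approximated by paths within a single piece. By the fact above, there is then a piece with feet in $R_k^2$ and in $B_k^2$, so (ii) occurs.

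It follows that $S_R$ and $S_B$ do not alternate along $\partial O_{k+1}$. Indeed, two points of $S_R$ are joined outside $O_{k+1}$ by their links and a part of $R_k$. The same holds for two points of $S_B$, and these two paths are disjoint. Since $O_{k+1}$ is Jordan, the two pairs cannot alternate. Hence the choice required in Step 1 is possible.

Second, suppose that $e_k\in R_k^6$ and $k<N$. By \eqref{eq:convex}, the tree path from $y$ stays in $K_n(m_{k+1})$ after entering it. So the part between its entrances to $K_n(m_{k+1})$ and $K_n(m_k)$ is trivial, or runs through one piece with a foot in $R_k^5$. All feet of this piece are in $R_k^4$.

By Corollary~\ref{cor:tight}, this part converges along a subsequence to a path in $K_{k+1}$ from $e_{k+1}$ to $e_k$. If it passes through $\partial$, we complete it by an arc of $\partial D$. By the fact above, its first point on $\partial O_k$ lies in $R_k^3$. Thus $e_{k+1}\in S_R$. As (i) does not occur at step $k+1$, we get $e_{k+1}\in R_{k+1}^6$.

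By induction, $e_0\in R_0$ implies $e_N\in R_N^6$. The tree path from $y$ meets the discrete cluster approximating $K'$ before it meets $K_n(m_N)$, or it starts at $\partial$. The argument just given then produces a link from $K'$ to $R_N^3$. In the same way, $e_0\in B_0$ produces a link from $K'$ to $B_N^3$. The set $K'$ is path connected and lies in $O_N\cap K_{N+1}$, so it cannot have links of both kinds. This proves \eqref{eq:rule}.

\medbreak
\noindent\emph{Step 4: conformal covariance.}
Extend $f:D\to D'$ to a homeomorphism of the sphere. It maps the clusters of $h$ to those of $h\circ f^{-1}$, and links to links. The pull-back of the rule for $D'$ is therefore a rule as in Step 1, except that lengths on $\partial O_k$ are measured by the pull-back of harmonic measure.

If $O_k\subset D$, this is the same measure. Otherwise it is comparable to it, because \eqref{eq:harnack} involves only Brownian motion inside $D$. Steps 2 and 3 are unaffected by such a change, apart from the constants. So the pulled-back rule also identifies $\pi(K,y)$, and $f(\pi(K,y))=\pi(f(K),f(y))$.
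\end{proof}

\section{Proof of Theorems \ref{thm:conv} to \ref{thm:conf} and concluding remarks}\label{sec:end}

Fix a countable dense set $\mathcal Z\subset D$. By Corollary~\ref{cor:tight}, we may assume that $\TT_n$ and the $\gamma_n^z$, $z\in\mathcal Z$, converge along our subsequence. All clusters in this section have levels $U+q$ with $q\le-1$ rational.

Fix $z\in\mathcal Z$. Parameterize the branches so that $\gamma_n^z\to\gamma$ uniformly, with $\gamma$ constant on no interval. By \eqref{eq:convex}, the branch meets each cluster $K_n$ during one time interval, possibly empty. Along a further subsequence these intervals converge to intervals $J(K)$.

If the branch meets $K_n$, it enters where the path from $z$ enters, and it leaves where the path from $\partial$ enters. If these two vertices differ, then the branch does meet $K_n$. We say that $K$ is \emph{crossed} if $\pi(K,z)\ne\pi(K,\partial)$. By Proposition~\ref{prop:entr}, the family of crossed clusters is determined by $(h,U)$.

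\begin{lemma}\label{lem:dense}
Every open time interval contains $J(K)$ for some crossed cluster $K$ of arbitrarily small diameter.
\end{lemma}

\begin{proof}
By Corollary~\ref{cor:tight} and Lemma~\ref{lem:clusters}(3), the interval contains a nondegenerate $J=J(K^*)$ for a cluster $K^*$ of arbitrarily small diameter. Suppose that no cluster contained in $K^*$ is crossed. Lower the level from that of $K^*$ in steps of $\eps_*$. Since low clusters are small, we reach a level $m$ such that $J$ is the interval of an $(m+\eps_*)$-cluster but not of an $m$-cluster.

Let $J'$ be the set of times in $J$ that are not interior to the interval of any $m$-cluster. Suppose that $\gamma(J')$ is a single point. Then $J'$ has empty interior, and every $m$-cluster with a nondegenerate interval in $J$ contains that point. Limit clusters are disjoint, so there is just one such cluster, and its interval is $J$. This contradicts the choice of $m$.

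We may thus choose $\eta>0$ smaller than both $\diam\gamma(J')$ and the distance from $K^*$ to $\partial D$. Take $\delta$ from Proposition~\ref{prop:descent}. Consider the part of $\gamma_n^z$ in the $(m+\eps_*)$-cluster above. It meets boundedly many $m$-clusters of diameter at least $\delta/2$. None is crossed, so in each of them the distance between entrance and exit tends to zero. By Lemma~\ref{lem:clusters}(2), we can replace the subpath in each by a path of vanishing diameter within the same cluster.

The result is an $(m+\eps_*)$-path that still approaches every point of $\gamma(J')$, so its diameter is at least $\eta$. It meets every $m$-cluster in a set of diameter less than $\delta$. This contradicts Proposition~\ref{prop:descent}.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:conv} and \ref{thm:det}]
We first check that the order of two disjoint crossed clusters $K^1,K^2$ is determined by $(h,U)$. Choose $z_1\in\mathcal Z$ in a bounded complementary component of $K^1$ that does not contain $K^2$. By (a), a circuit in $K^1_n$ separates $z_1$ from $K_n^2$ and from $\partial$. If the branch visits $K^1$ first, then $\pi(K^2,z_1)=\pi(K^2,z)$. Otherwise $\pi(K^2,z_1)=\pi(K^2,\partial)$. These two points differ, so Proposition~\ref{prop:entr} determines the order.

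Now couple two subsequential limits $\gamma,\gamma'$ of $\gamma_n^z$ with the same $(h,U)$, conditionally independently. Given $\eta>0$, Lemma~\ref{lem:dense} provides finitely many crossed clusters of diameter at most $\eta$ such that, for both curves, the subpaths between consecutive visits have diameter at most $\eta$. We can require the same of the initial and final subpaths. Clusters are nested or disjoint, so we may keep only the maximal ones. Both curves start at $z$ and visit these clusters in the same order, so their distance is at most $4\eta$.

Hence $\gamma=\gamma'$. The limit is thus a function $\gamma^z$ of $(h,U)$ that does not depend on the subsequence. Since $(h,\gamma^z)$ is independent of $U$, it is a function of $h$ alone.

It remains to identify the limit of $\TT_n$. By Corollary~\ref{cor:tight}, every branch of diameter greater than $2\eta$ meets one of a tight number of clusters of diameter at most $\eta$ before it has moved by $2\eta$. After leaving that cluster, it coincides with the branch of any point of $\mathcal Z$ surrounded by the cluster. The remaining branches are close to constant curves on $\partial D$. So the limit of $\TT_n$ is the closure of the set consisting of the $\gamma^z$, $z\in\mathcal Z$, and the constant curves on $\partial D$. This is a function of $h$.

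Finally, joint convergence in law to $(h,\TT(h))$ implies convergence in probability whenever $\phi_n\to h$ in probability.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:conf}]
Use $\mathcal Z$ in $D$ and $f(\mathcal Z)$ in $D'$. By Proposition~\ref{prop:entr}, $f$ maps the crossed clusters for $(h,z)$ to those for $(h\circ f^{-1},f(z))$ and preserves their order. The comparison of $\gamma$ and $\gamma'$ above now gives $f(\gamma^z(h))=\gamma^{f(z)}(h\circ f^{-1})$. Since $f$ extends to a homeomorphism of the closed domains, taking closures gives the statement for $\TT$.
\end{proof}

\begin{remark}
By Theorem~\ref{thm:conf}, the continuum tree can be defined in any simply connected proper subdomain of the plane by conformal transport, with branches ending at prime ends.
\end{remark}

\begin{remark}
By Theorem~\ref{thm:harm}, $T$ has the same edge marginals and exit laws as the weighted uniform spanning tree. We do not claim that the two trees, or their scaling limits, have the same law. We have not determined the dimension of the limiting branches, whether they are simple, or whether they are SLE curves.
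\end{remark}

\begin{remark}
The Brownian bridges on the edges are essential to Theorem~\ref{thm:harm} and Proposition~\ref{prop:LW}. We expect the same limit when the heights are computed from the vertex values alone, but the proof does not cover that model.
\end{remark}

\end{document}
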